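\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\P{\mathbb P}
\def\ooo{\mathcal O}\def\sss{\mathcal S}\def\zzz{\mathcal Z}\def\lll{\mathcal L}
\def\La{{\textstyle\bigwedge}}

\title{\textbf{Arithmetic monodromy of hypergeometric integrals}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\slshape\bfseries Abstract.} We study the monodromy group of the
hypergeometric integrals of $n$ hyperplanes in general position in $\P^k$, with
rational exponents and $2\le k\le n-4$. We prove that it is arithmetic as soon
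as a proper subset of the exponents has an integer sum, with a possible
exception for some exponents on six lines. This settles the problem ``thin or
arithmetic'' for the Calabi--Yau double covers of $\P^k$ in every dimension, and
for all cyclic covers in this range whose arithmetic group is not cocompact. The
proof writes the vanishing simplices as alternating sums of cones at the
vertices of the arrangement, and reads their intersection numbers from two
triangular matrices.

\section{Introduction and main result}

It is usually hard to tell whether the monodromy group of a family of varieties
is arithmetic or has infinite index in the arithmetic group containing it. The
question goes back to Griffiths and Schmid \cite{GrS}, and it is a central one
in Sarnak's study of thin groups \cite{Sa}. Among hypergeometric families both
answers occur \cite{DM,BT,SV}. For $n$ points on the line, Venkataramana
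\cite{V2,V3} proved arithmeticity when the exponents have the same exact
denominator $d$ and $n$ is at least about $2d$. In higher dimension, Matsumoto,
Sasaki and Yoshida \cite{MSY} determined the group for six lines with exponents
$1/2$. For double and cyclic covers of $\P^k$ branched along hyperplanes, Sheng,
Xu and Zuo \cite{SXZ} and Xu \cite{Xu} proved Zariski density. To our knowledge
arithmeticity has remained open for these families, already for the double
covers of $\P^3$ branched along eight planes. We prove it here, and we allow
unequal exponents.

Let $f_1,\dots,f_n$ be linear forms on $\C^{k+1}$, any $k+1$ of which are
independent, and let $\zzz$ be the space of such $n$-tuples. Let $H_j\subset\P^k$
be the hyperplane $f_j=0$, and let $U=\P^k\setminus\bigcup H_j$. We fix exponents
$\alpha_j\in\Q\setminus\Z$ with $\sum\alpha_j=0$, and for $S\subset\{1,\dots,n\}$
we write
$$
a_j=e^{2\pi i\alpha_j},\qquad a_S=\prod_{j\in S}a_j,\qquad
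\Pi_S=\prod_{j\in S}(1-a_j).
$$
Let $E=\Q(a_1,\dots,a_n)$ and let $F$ be its maximal real subfield. The branches
of $\Phi=\prod f_j^{\alpha_j}$ span a local system $\lll$ of $E$-lines on $U$.
The hypergeometric integrals of Aomoto and Gelfand are taken over the elements of
$$
V=H_k(U,\lll).
$$
This space has dimension $\binom{n-2}k$ and coincides with the locally finite
homology. It carries a nondegenerate intersection form $h$, linear in the first
argument, with $h(y,x)=(-1)^k\overline{h(x,y)}$ (see \cite{AK,KY}).

The {\it monodromy group} $\Gamma$ is the image of $\pi_1(\zzz)$ in $GL(V)$. It
preserves $h$ and the $\ooo_E$-lattice of integral cycles. Let $G$ be the
$F$-group of isometries of $h$ of determinant one. It is special unitary if
$E\ne\Q$, and symplectic or special orthogonal if $E=\Q$. We write $G(\ooo_F)$
for the stabilizer of the lattice in $G(F)$.

\begin{definition}
A subgroup of $\Gamma$ is {\it arithmetic} if it contains a subgroup of finite
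index of $G(\ooo_F)$. A nonempty proper subset $T\subset\{1,\dots,n\}$ is
{\it resonant} if $a_T=1$.
\end{definition}

The complement of a resonant subset is resonant, and both have at least two
elements.

\begin{theorem}\label{main}
Let $2\le k\le n-4$, and suppose that there is a resonant subset $T$. If
$(k,n)=(2,6)$, suppose in addition that $|T|\ne3$ or that all the $a_j$ are
equal. Then $\Gamma$ is arithmetic.
\end{theorem}

The cyclic cover $w^d=f_1\cdots f_m$ corresponds to $m$ exponents congruent to
$1/d$. Here $n=m$ if $d$ divides $m$. Otherwise $n=m+1$, the last hyperplane
being at infinity.

\begin{corollary}\label{cyclic}
For the cyclic cover with $2\le k\le n-4$, the group $\Gamma$ is arithmetic
whenever $m>d$.
\end{corollary}

Indeed, any $d$ of the $m$ hyperplanes form a resonant subset, and if $d=3$ and
$n=6$ then all the $a_j$ are equal. For $m\le d$ the form $h$ is definite up to a
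scalar, by \cite{DM} and (\ref{wedge}) below. So the Corollary covers exactly the
cases in which $G(\ooo_F)$ is not cocompact.

\begin{remark}
We do not decide the case without resonant subsets, nor the case of six lines
excluded in the Theorem. For a given common denominator $d$ these are finitely
many cases. Indeed, if $n>d$, then two of the products $a_1\cdots a_j$,
$0\le j<n$, coincide, and this gives a resonant subset.
\end{remark}

\begin{example}
Let $n=2k+2$, $k\ge2$, and $a_j=-1$ for all $j$. This is the family of
Calabi--Yau double covers of $\P^k$. Its monodromy group is an arithmetic subgroup
of a symplectic group ($k$ odd) or an orthogonal group ($k$ even) in dimension
$\binom{2k}k$. For eight planes in $\P^3$ it is commensurable with $Sp_{20}(\Z)$.
\end{example}

\begin{example}
Take exponents congruent to $(3,3,3,3,5,7)/12$; the last two form a resonant
subset. For $k=1$ the monodromy group is the non-arithmetic Deligne--Mostow
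lattice acting on the three-dimensional ball \cite{DM}. Hence the hypothesis
$k\ge2$ cannot be dropped. For $k=2$ the same exponents give an arithmetic group.
\end{example}

One step of the proof parallels the computation of Stokes matrices by
Glutsyuk and Sabot \cite{GS}. They attach a cone to each vertex of an
arrangement, express the domains as signed sums of cones, and obtain triangular
transition matrices. We use an analogous system of cones to make the monodromy
explicit. We then produce a unipotent element from two reflections whose roots
differ by an isotropic vector, and spread it by the stabilizer of that vector.
This last device is classical (see \cite{Be,V2,V3}). The new points are the choice
of the isotropic vector and the determination of the roots orthogonal to it.

\section{Cones and simplices. The plan of the proof of Theorem \ref{main}}

\subsection{Cones and simplices}

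We regard $\C^{k+1}$ as the space of polynomials $p$ of degree at most $k$. As
base point of $\zzz$ we take $f_j(p)=p(t_j)$, where $t_1,\dots,t_n$ lie on the
unit circle in cyclic order. Then $U$ is the $k$-th symmetric power of
$\P^1\setminus\{t_1,\dots,t_n\}$, and $\Phi$ is the product of $k$ copies of
$\prod(t_j-z)^{\alpha_j}$. Let $V_1$ be the space $V$ for $k=1$. The K\"unneth
formula gives, after rescaling $h$ by a rational constant (cf.\ \cite{IK}),
\begin{equation}\label{wedge}
V=\La^kV_1,\qquad
h(x_1\wedge\dots\wedge x_k,\,y_1\wedge\dots\wedge y_k)=\det\big(h(x_p,y_q)\big).
\end{equation}

Let $r_j$ be the radius from $0$ to $t_j$, loaded with a fixed branch on the open
unit disc. The differences $r_i-r_j$ are locally finite cycles. Their
intersection numbers \cite{KY} are obtained, up to a common sign that we
normalize, by restricting the sesquilinear form $\sigma$ with matrix
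$$
\sigma(r_i,r_j)=C^+_{ij}=\begin{cases}1,&i<j,\\ (1-a_i)^{-1},&i=j,\\ 0,&i>j.\end{cases}
$$
This holds for one of the two directions of numbering, and we choose that one.
Let $J$ be the matrix with all entries equal to $1$. The matrix $C^-=C^+-J$ is
lower triangular, with diagonal entries $a_i/(1-a_i)$. Put
\begin{equation}\label{rho}
\rho_t=\sum_{j\le t}a_1\cdots a_{j-1}(1-a_j)\,r_j.
\qquad\text{Then}\quad \sigma(\rho_t,r_j)=1\ \text{ for } j\le t.
\end{equation}
The coefficients of $\rho_t$ have sum $1-a_1\cdots a_t$. Since $C^+$ is
invertible, $\rho_n$ spans the radical of $\sigma$ on the span of the $r_i-r_j$.
So $V_1$ is the quotient of that span by $E\rho_n$. Note that all the
coefficients of $\rho_n$ are nonzero.

For a closed disc $D\subset\P^1$ with $m$ marked points in its interior and none
on its boundary, $1\le m<n$, let $W_D\subset V_1$ be the span of the arcs in $D$
that join them. It has dimension $m-1$. Disjoint arcs are orthogonal, so
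$W_D^\perp=W_{D^c}$, where $D^c$ is the complementary disc. We write $W_S$ when
$D$ is a thin neighborhood of the convex hull of the points $t_s$, $s\in S$. Thus
$W_S$ is spanned by the $r_i-r_j$ with $i,j\in S$.

For $|B|=k$, the product $r_B=\bigwedge_{b\in B}r_b$ is a chain with a corner at
the vertex $\bigcap_{b\in B}H_b$. These chains play the role of the cones of
\cite{GS}. To $S=\{s_0<\dots<s_k\}$ we attach the {\it simplex}
$$
\delta_S=\sum_{p=0}^k(-1)^p\,r_{S\setminus s_p}
=(r_{s_1}-r_{s_0})\wedge\dots\wedge(r_{s_k}-r_{s_{k-1}})\in V .
$$
It spans $\bigwedge^kW_S$, and the simplices span $V$.

\begin{proposition}\label{gram}
In terms of the minors with rows $S$ and columns $S'$,
\begin{equation}\label{minors}
h(\delta_S,\delta_{S'})=\det C^+_{S,S'}-\det C^-_{S,S'}.
\end{equation}
In particular $h(\delta_S,\delta_S)=(1-a_S)/\Pi_S$. For $|B|=k$ and $i\notin B$,
put
$$
\gamma_i=\Big(\prod_{b\in B,\ b<i}(-a_b)\Big)\,\delta_{B\cup i}.
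$$
Then
\begin{equation}\label{edge}
\Pi_B\,h(\gamma_i,\gamma_j)=\begin{cases}1,&i<j,\\ a_B,&i>j.\end{cases}
\end{equation}
\end{proposition}

The Proposition is proved in 2.3. We call two $(k+1)$-subsets {\it adjacent} if
they have $k$ elements in common. By (\ref{edge}), adjacent simplices are never
orthogonal.

In the next statement we also allow real nonintegral exponents, with $E$ replaced
by $\C$.

\begin{proposition}\label{PL}
Let $D$ be a disc whose set of marked points $S$ has $k+1$ elements. There is an
element $R_D\in\Gamma$, depending continuously on the exponents, with the
following property. If $a_S\ne1$, then $R_D$ multiplies the line
$\bigwedge^kW_D$ by $a_S$ and fixes its orthogonal hyperplane pointwise.
\end{proposition}

This is a form of the Picard--Lefschetz formula \cite{Ph,MSTY,Xu}, and a proof is
given in the Appendix. Denote by $x\otimes y$ the operator $v\mapsto h(v,y)x$,
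and write $R_S$ for $R_D$ when $D$ is the neighborhood of the convex hull. The two
Propositions give
\begin{equation}\label{refl}
R_S=1-\Pi_S\,\delta_S\otimes\delta_S
\end{equation}
when $a_S\neq1$, and hence in all cases by continuity. Let $\Gamma_0\subset\Gamma$
be the group generated by the $R_S$. It does not change under a cyclic shift of
the numbering.

\begin{lemma}\label{product}
Let $|B|=k$, and let $P=\{i_1<\dots<i_q\}$ be disjoint from $B$. Put
\begin{equation}\label{defe}
c=R_{B\cup i_q}\cdots R_{B\cup i_1},\qquad
e=\sum_{p=1}^q a_{i_1}\cdots a_{i_{p-1}}(1-a_{i_p})\,\gamma_{i_p}.
\end{equation}
Then $c\gamma_i=a_B(\gamma_i-e)$ for every $i\in P$.
\end{lemma}

This Lemma is also proved in 2.3.

\subsection{The plan of the proof}

Let $e\in V$ be a nonzero isotropic vector. The form $h$ is nondegenerate on
$M=e^\perp/Ee$. Let $U_e$ be the group of isometries that fix $e$ and act
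trivially on $M$. It is the unipotent radical of the stabilizer of $Ee$ in $G$.
Each $g\in U_e$ has a {\it translation part} $\tau(g)\in M$, defined by
$$
gx=x+h(x,\tau(g))\,e,\qquad x\in e^\perp .
$$
The map $\tau$ is a homomorphism onto $M$. If $R$ is an isometry fixing $e$, then
$\tau(RgR^{-1})=R\tau(g)$. If $\tau(g)=y$ and $\tau(g')=z$, then
\begin{equation}\label{comm}
[g,g']=1\pm\big(h(y,z)-h(z,y)\big)\,e\otimes e ,
\end{equation}
and these commutators fill the kernel of $\tau$. We use the following theorem of
Tits, Vaserstein, Raghunathan and Venkataramana (see \cite{V1}, and \cite{V3} for
this formulation).

\begin{theorem}\label{gen}
Let $G$ be an absolutely almost simple group over a number field $F$, of $F$-rank
at least $2$. Let $U^\pm$ be the unipotent radicals of two opposite proper
parabolic $F$-subgroups. If a subgroup of $G(\ooo_F)$ contains subgroups of finite
index of $U^+(\ooo_F)$ and of $U^-(\ooo_F)$, then it has finite index in
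$G(\ooo_F)$.
\end{theorem}

A duality will reduce Theorem \ref{main} to the following situation:
\begin{equation}\label{setting}
k\ge2,\qquad n\ge 2k+2,\qquad T=\{1,\dots,t\}\ \text{is resonant},\qquad t\ge k+1.
\end{equation}
In this situation we cut the indices into three intervals
$$
B=\{1,\dots,k\},\qquad P=\{k+1,\dots,t\},\qquad Q=\{t+1,\dots,n\},
$$
and we take for $e$ the vector (\ref{defe}). Since $a_T=1$, we have
$\rho_t\in W_T$, and $\rho_t\perp W_T$ by (\ref{rho}). Writing $\rho_t$ as a
combination of the $r_j-r_k$, we find
\begin{equation}\label{ewedge}
e=\pm(r_2-r_1)\wedge\dots\wedge(r_k-r_{k-1})\wedge\rho_t .
\end{equation}
Thus $e$ is nonzero and orthogonal to $\bigwedge^kW_T$, which contains $e$ and the
$\gamma_i$, $i\in P$. In particular $e$ is isotropic.

\begin{lemma}\label{spread}
Assume {\rm(\ref{setting})}. If there is an element $g\in\Gamma_0\cap U_e$ with
$\tau(g)\ne0$, then $\Gamma_0$ is arithmetic.
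\end{lemma}

\begin{lemma}\label{exist}
Assume {\rm(\ref{setting})}. Such an element exists in each of the following cases:

{\rm(i)} $t\ge k+2$;

{\rm(ii)} $k\ge3$ and every resonant subset has $k+1$ elements;

{\rm(iii)} $k=2$, $n=6$, $t=3$ and $a_1=\dots=a_6$.
\end{lemma}

Both Lemmas are proved in Section 3, where the Theorem is deduced from them.

\subsection{The intersection numbers. Proof of Proposition \ref{gram}}

In the minor $\det(C^++xJ)_{S,S'}$, subtract from each row the preceding one, and
do the same with the columns. Then $x$ remains only in the upper left entry, and
the complementary minor is $h(\delta_S,\delta_{S'})$. Hence
$$
\det(C^++xJ)_{S,S'}=\det C^+_{S,S'}+x\,h(\delta_S,\delta_{S'}).
$$
Taking $x=-1$ gives (\ref{minors}). For $S=S'$ both minors are triangular, which
gives the value of $h(\delta_S,\delta_S)$.

Now let $S=B\cup i$ and $S'=B\cup j$ with $i<j$, and let $b_1<\dots<b_q$ be the
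elements of $B$ between $i$ and $j$. Both minors are block triangular. There is a
block of size one for each other element of $B$, and one block with rows
$i,b_1,\dots,b_q$ and columns $b_1,\dots,b_q,j$. For $C^-$ the first row of this
block vanishes. For $C^+$, subtract from each column of the block the following
one. The first row becomes $(0,\dots,0,1)$, and the complementary minor is
triangular with diagonal entries $a_{b_p}/(1-a_{b_p})$. Therefore
$$
h(\delta_{B\cup i},\delta_{B\cup j})=\Pi_B^{-1}\prod_{p=1}^q(-a_{b_p}).
$$
This is (\ref{edge}) for $i<j$. The case $i>j$ follows from the symmetry of $h$
and the identity $\overline{\Pi}_B=(-1)^k\Pi_B/a_B$. \hfill$\Box$

\begin{proof}[Proof of Lemma \ref{product}]
Apply the factors of $c$ one after another to $x=\sum_{j\in P}x_j\gamma_j$. The
factor $R_{B\cup i}$ changes only the coefficient of $\gamma_i$; let $x_i'$ be its
new value. By (\ref{edge}) and (\ref{refl}),
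$$
x_i'=a_Bx_i-(1-a_i)\,s_i,\qquad\text{where}\quad
s_i=\sum_{j<i}x_j'+a_B\sum_{j\ge i}x_j .
$$
The next value of $s$ is $s_i+x_i'-a_Bx_i=a_is_i$, and the first value is
$a_B\sum x_j$. Hence $cx=a_Bx-a_B(\sum x_j)\,e$.
\end{proof}

\section{The relations between reflections and translations. Proof of Theorem \ref{main}}

\begin{proof}[Proof of Lemma \ref{spread}]
{\it The simplices orthogonal to $e$.} By (\ref{ewedge}), $e$ spans
$\bigwedge^kW$, where $W=W_B+E\rho_t$. The spaces $W_P$ and $W_Q$ are orthogonal
to $W$, because disjoint intervals give orthogonal spaces and $\rho_t\perp W_T$.
Their sum is direct in $V_1$, because $\rho_n$ has nonzero coefficients on $B$. It
has dimension $n-k-2$, so
$$
W^\perp=W_P\oplus W_Q .
$$
The space $W^\perp\wedge\bigwedge^{k-1}V_1$ is a hyperplane of $V$ orthogonal to
$e$, and so it equals $e^\perp$. Put
$$
\sss=\{S:\ |S|=k+1,\ \ |S\cap P|\ge2\ \text{ or }\ |S\cap Q|\ge2\}.
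$$
For $i\ne j$, the simplices $\delta_S$ with $i,j\in S$ span
$(r_i-r_j)\wedge\bigwedge^{k-1}V_1$. Hence the $\delta_S$, $S\in\sss$, span
$e^\perp$. In particular the corresponding $R_S$ fix $e$.

The family $\sss$ is connected under adjacency. Indeed, the sets containing a
given pair form a connected family. Since $k+1\ge3$, any two overlapping pairs lie
in a common set. Finally, if $|P|\ge2$, a set with two elements in $P$ and one in
$Q$ is adjacent to a set with two elements in $Q$. Each $S\in\sss$ has a neighbor
in $\sss$, so the class of $\delta_S$ in $M$ is nonzero by (\ref{edge}).

{\it The translations span $M$.} Let $A\subset M$ be the $\Q$-span of
$\tau(\Gamma_0\cap U_e)$. It is nonzero, and it is stable under $R_S$ for
$S\in\sss$. Put
$$
A_S=\{\lambda\in E:\ \lambda\delta_S\in A\}.
$$
A nonzero $y\in A$ is not orthogonal to all the $\delta_S$, $S\in\sss$. Applying
$R_S-1$ to $y$, we see that some $A_S$ is nonzero. If $S,S'\in\sss$ are adjacent,
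the operator $R_{S'}-1$ gives
\begin{equation}\label{transport}
\Pi_{S'}\,h(\delta_S,\delta_{S'})\,A_S\subset A_{S'} ,
\end{equation}
with a nonzero factor. By symmetry and connectedness, all the $A_S$ have the same
positive dimension over $\Q$, and (\ref{transport}) is an equality. Thus the
subfield
$$
E_0=\{\mu\in E:\ \mu A_S\subset A_S\}
$$
does not depend on $S\in\sss$. It contains the eigenvalue $a_S$ of $R_S$. It also
contains the product of the factors (\ref{transport}) along any closed path in
$\sss$.

We claim that $E_0=E$. Fix an index $m$. There is a $k$-subset $B'$ that avoids
$m$ and has two elements in $P$ or two elements in $Q$. Indeed, two elements of
$Q$ can be used unless $m\in Q$ and $|Q|=2$, and in that case $|P|=n-k-2\ge2$. All
the sets $B'\cup i$, $i\notin B'$, belong to $\sss$. Choose $i<j<l$ outside $B'$,
and go around the triangle $B'\cup i$, $B'\cup j$, $B'\cup l$ in both directions.
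By (\ref{edge}), the two products are
$$
(1-a_i)(1-a_j)(1-a_l)\,a_{B'}\qquad\text{and}\qquad
(1-a_i)(1-a_j)(1-a_l)\,a_{B'}^2 .
$$
Hence $a_{B'}\in E_0$, and so $a_m=a_{B'\cup m}/a_{B'}\in E_0$. This proves the
claim. It follows that $A_S=E$ for all $S\in\sss$, and that $A=M$.

{\it Conclusion.} By (\ref{comm}), the group $\Gamma_0\cap U_e$ is Zariski dense in
$U_e$, regarded as a group over $\Q$. A Zariski dense subgroup of the integral
points of a unipotent $\Q$-group has finite index \cite[Chapter II]{Ra}. So
$\Gamma_0\cap U_e$ has finite index in $U_e(\ooo_F)$.

Choose any $S$ with $h(e,\delta_S)\ne0$, and put $e'=R_Se$. Then
$$
h(e',e)=-\Pi_S\,h(e,\delta_S)\,h(\delta_S,e)\ne0 .
$$
So $U_e$ and $U_{e'}=R_SU_eR_S^{-1}$ are the unipotent radicals of opposite
parabolic subgroups, and $\Gamma_0$ contains subgroups of finite index of the
integral points of both.

The subspace $\rho_t\wedge\bigwedge^{k-1}(\rho_t^\perp)$ of $V$ is totally
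isotropic, of dimension $\binom{n-4}{k-1}\ge2$. Hence $G$ has $F$-rank at least
$2$. It is absolutely almost simple, since $\dim V\ge6$. Theorem \ref{gen} now
proves the Lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{exist}]
{\it Case} (i). Put $R=R_{B\cup t}$ and $\gamma=\gamma_t$, and let $c$ be as in
(\ref{defe}). Both $R$ and $c$ fix $e$. By Lemma \ref{product},
$$
cRc^{-1}=1-\Pi_{B\cup t}\,(\gamma-e)\otimes(\gamma-e).
$$
Hence the element $g=R^{-1}cRc^{-1}$ satisfies
$$
gx=x+\Pi_{B\cup t}\,h(x,\gamma)\,e,\qquad x\in e^\perp .
$$
The vectors $\gamma_i$, $i\in P$, are independent, and $|P|\ge2$. Therefore
$\gamma\notin Ee$, and $\tau(g)\ne0$.

{\it Case} (ii). Here $n=2k+2$, and $e$ is proportional to $\delta_T$. We merge the
first two points. The pair $\{1,2\}$ is not resonant, so $\beta=r_2-r_1$ is not
isotropic, and there is an orthogonal decomposition
$$
V=V'\oplus\La^k(\beta^\perp),\qquad V'=\beta\wedge\La^{k-1}(\beta^\perp).
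$$
The space $\beta^\perp=W_{\{3,\dots,n\}}$, with its form, is the space $V_1$ of the
$n-1$ exponents $\alpha_1+\alpha_2,\alpha_3,\dots,\alpha_n$, with scalars extended
to $E$. So $V'$ is the space $V$ of these exponents in dimension $k-1$, the form
being multiplied by $h(\beta,\beta)$. Let $\Gamma_0'$ be the corresponding group.

We check that each generator $R'_{S'}$ of $\Gamma_0'$ is the restriction to $V'$ of
an element of $\Gamma_0$. Suppose first that $S'$ contains the merged point, and
let $S$ be obtained by replacing that point by $1$ and $2$. The space attached to
$S'$ is $W_S\cap\beta^\perp$, so the simplex of $S'$ is proportional to $\delta_S$.
The eigenvalue is $a_S$ in both cases. Hence $R_S$ restricts to $R'_{S'}$ if
$a_S\ne1$, and by continuity in general.

Suppose now that $S'$ does not contain the merged point. Then $|S'|=k$, so
$a_{S'}\ne1$. Apply Lemma \ref{product} to the sets $S'$ and $\{1,2\}$. The element
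$c=R_{S'\cup2}R_{S'\cup1}$ multiplies $\gamma_1-\gamma_2$ by $a_{S'}$, and this
vector is, up to sign, the simplex of $S'$ in $V'$. The plane spanned by
$\gamma_1,\gamma_2$ is the sum of $E(\gamma_1-\gamma_2)$ and a line in
$\bigwedge^k(\beta^\perp)$. So a vector of $V'$ orthogonal to $\gamma_1-\gamma_2$
is orthogonal to this plane, and $c$ fixes it. Hence $c$ restricts to $R'_{S'}$.

In the merged system, $Q$ is resonant and has $(k-1)+2$ elements. Moreover
$k-1\ge2$ and $n-1\ge2(k-1)+2$. After a cyclic shift of the numbering, case (i) and
Lemma \ref{spread} show that $\Gamma_0'$ is arithmetic.

The line $Ee$ is spanned by a simplex of the merged system, and we scale $e$ to be
that simplex. The form of the merged system has Witt index at least $2$. So there
is an isotropic vector $f\perp e$, independent of $e$ and rational over the field
of the merged system. The group $\Gamma_0'$ meets $U_f$ in a lattice, so it
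contains an element moving $e$ by a nonzero multiple of $f$. After rescaling $f$
we obtain $u\in\Gamma_0$ with $u^{\pm1}e=e\pm f$. Write $R_T=1+\kappa\,e\otimes e$,
with $\kappa\neq0$. Then
$$
g=(uR_Tu^{-1})(u^{-1}R_T^{-1}u)=1+2\kappa\,(e\otimes f+f\otimes e)
$$
belongs to $U_e$, and $\tau(g)\ne0$.

{\it Case} (iii). Here $a_j=a$ is a primitive cube root of unity, $F=\Q$, and
$\Pi=(1-a)^3$ is purely imaginary. For $m=1,2,3$, write $\delta_m$ and $R_m$ for
the simplex and the generator attached to $\{m,m+1,m+2\}$. The three simplices are
isotropic, and $e$ is proportional to $\delta_1$. We have $\delta_3\perp\delta_1$,
because $\{3,4,5\}\in\sss$.

By (\ref{edge}), the ratio of $h(\delta_1,\delta_2)$ to $h(\delta_3,\delta_2)$ is a
root of unity. Multiply $\delta_3$ by it; this does not affect (\ref{refl}). Then
$f=\delta_3-\delta_1$ is isotropic, orthogonal to $\delta_1,\delta_2,\delta_3$, and
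independent of $\delta_1$. The element
$$
g_1=R_3R_1^{-1}=1-\Pi\,(\delta_1\otimes f+f\otimes\delta_1+f\otimes f)
$$
lies in $U_f$, with translation part $y=\Pi\delta_1$. Its conjugate
$g_2=R_2g_1R_2^{-1}$ lies in $U_f$, with translation part $z=R_2y$. The number
$h(z,y)=-\Pi\,|h(y,\delta_2)|^2$ is a nonzero rational multiple of $\Pi$. By
(\ref{comm}), $[g_1,g_2]=1+\lambda\Pi\,f\otimes f$ with $\lambda\in\Q^*$. A suitable
product of powers of $g_1$ and $[g_1,g_2]$ is therefore
$$
g=1-N\Pi\,(\delta_1\otimes f+f\otimes\delta_1),\qquad N\in\Z\setminus\{0\}.
$$
It belongs to $U_e$, and $\tau(g)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $n\ge2k+2$. Choose a resonant subset $T$ of maximal cardinality
$t$, and number the hyperplanes so that $T=\{1,\dots,t\}$. Since complements of
resonant subsets are resonant, $t\ge n/2\ge k+1$. So (\ref{setting}) holds. If
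$t\ge k+2$, we are in case (i) of Lemma \ref{exist}. If $t=k+1$, then $n=2k+2$ and
every resonant subset has $k+1$ elements. We are then in case (ii) if $k\ge3$, and
in case (iii), by hypothesis, if $k=2$. By Lemmas \ref{exist} and \ref{spread},
$\Gamma_0$ is arithmetic, and hence so is $\Gamma$.

Now let $n<2k+2$, and put $k'=n-2-k$. Then $k'\ge2$ and $n>2k'+2$. By the first
part, the group $\Gamma_0$ acting on $\bigwedge^{k'}V_1$ is arithmetic. We transfer
this by duality (cf.\ \cite{GG}). Fix a generator $\omega$ of
$\bigwedge^{n-2}V_1$, and define
$$
*:\La^{k'}V_1\to\La^kV_1\qquad\text{by}\qquad x\wedge *y=h(x,y)\,\omega .
$$
This is an antilinear similitude, and it takes $\ooo_E$-lattices to
$\ooo_E$-lattices. For a disc $D$ whose set of marked points $S$ has $k'+1$
elements, it maps $\bigwedge^{k'}W_D$ onto
$\bigwedge^kW_D^\perp=\bigwedge^kW_{D^c}$. Also $\overline{a_S}=a_{S^c}$. Hence
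$*R_D*^{-1}=R_{D^c}$ when $a_S\ne1$, and by continuity in all cases. By Proposition
\ref{PL}, $\Gamma$ contains $*\Gamma_0*^{-1}$, which is arithmetic. Theorem
\ref{main} is proved.
\end{proof}

\section{Appendix: the Picard--Lefschetz formula}

We prove Proposition \ref{PL}. Moving the marked points gives a path in $\zzz$,
and parallel transport along it respects (\ref{wedge}). We may therefore assume
that $D=\{|z|\le\eta\}$, that $t_s=\eta u_s$ for $s\in S$, with fixed distinct
$u_s$ in the open unit disc, and that $|t_j|\ge1$ for $j\notin S$.

In the affine chart of monic polynomials $p$, use the coefficients of
$\eta^{-k}p(\eta z)$ as coordinates. The hyperplanes $H_s$, $s\in S$, are then
independent of $\eta$. The other hyperplanes leave every compact set as
$\eta\to0$. So for small $\eta$ there is a large ball $\mathcal B$ that meets only
the $H_s$, $s\in S$, and contains their vertices and the $k$-th symmetric power of
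$D$. The complement of these $k+1$ hyperplanes in $\mathcal B$ is homotopy
equivalent to the $k$-skeleton of a $(k+1)$-torus \cite{Ha}. Hence
$H_k(\mathcal B\cap U,\lll)$ is one-dimensional. Its image in $V$ is
$\bigwedge^kW_D$, since that line is represented by a product of regularized arcs
in $D$.

Now shrink the $k+1$ hyperplanes by homotheties centered at the center of
$\mathcal B$, keeping the others fixed. After a small perturbation this path stays
in $\zzz$. It ends near a general point of the divisor on which the $H_s$,
$s\in S$, are concurrent. No other hyperplane enters $\mathcal B$, so the line
$\bigwedge^kW_D$ is carried to the image of the local homology. Let $R_D$ be the
monodromy along a small loop around the divisor. The family is trivial away from
the point of concurrence, so $R_D-1$ takes its values in that line.

In local coordinates, the loop can be written with the hyperplanes
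$$
x_1=0,\ \dots,\ x_k=0,\qquad x_1+\dots+x_k=\varepsilon e^{i\theta},\quad
0\le\theta\le2\pi .
$$
The local cycle is the cone $e^{i\theta}\mathbb R_+^k$, truncated by the last
hyperplane. After a full turn this chain comes back to itself, and $\Phi$ is
multiplied by $a_S$. So $R_D$ multiplies $\bigwedge^kW_D$ by $a_S$. If $a_S\ne1$,
an isometry with these properties fixes the orthogonal hyperplane. Finally, $R_D$
is the monodromy along a fixed loop, so it depends continuously on the exponents.
\hfill$\Box$

\end{document}
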